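\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\M}{\mathcal{M}(J,f)}
\newcommand{\hx}{\widehat{x}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\ophi}{\overline{\phi}}
\newcommand{\ci}{\chi_{\inf}}
\newcommand{\cs}{\chi_{\sup}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Ground states and rigidity for rational maps}
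\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a rational map has an invariant measure of positive entropy that minimizes or maximizes the Lyapunov exponent on the Julia set, then it is a power map, a Chebyshev map, or a Latt\`es map. No hyperbolicity and no genericity is assumed. For every other rational map the residual entropy of the geometric potential at zero temperature vanishes, both asymptotes of the pressure function pass through the origin, and the Lyapunov spectrum vanishes at its positive endpoints.

We also treat real-analytic potentials on the Riemann sphere. For every rational map that is not a Latt\`es map, an ergodic maximizing measure of positive entropy is carried by an invariant real algebraic curve, unless all invariant measures on the Julia set are maximizing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

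A recurring theme in complex dynamics is that a rational map whose ergodic theory is too regular must come from an affine map. A rational map $f\colon\hC\to\hC$ of degree $d\geq2$ is called \emph{exceptional} if it is conjugate to a power map $z^{\pm d}$, is conjugate to a Chebyshev polynomial or its negative, or is a Latt\`es map (see \cite{Mil06}). A.~Zdunik \cite{Zd90} showed that only for these maps does the measure of maximal entropy have the dimension of the Julia set. G.~Levin \cite{Le90} characterized them by their local symmetries, and Zhuchao~Ji and Junyi~Xie \cite{JX23} by the presence of an infinite linear repeller. We show in this paper that the same list governs the thermodynamic formalism at zero temperature.

Let $J$ be the Julia set of $f$, and $\M$ the set of invariant Borel probability measures on $J$. For a potential $\phi$, put
\begin{equation*}
Q(f,\phi)\coloneqq\sup_{\mu\in\M}\int\!\phi\,\mathrm{d}\mu .
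\end{equation*}
A measure attaining the supremum is \emph{$\phi$-maximizing}. If $\phi$ is continuous, then every \emph{ground state}, i.e., every limit of equilibrium states of $t\phi$ as $t\to+\infty$, is $\phi$-maximizing. The guiding expectation of ergodic optimization is that such measures have low complexity \cite{YH99,Je19}.

For expanding maps and generic H\"older potentials, I.~D.~Morris \cite{Mo08} proved that maximizing measures have zero entropy in the symbolic setting, and G.~Contreras \cite{Co16} proved that they are periodic. Zhiqiang~Li and Yiwei~Zhang \cite{LZ25} brought generic periodicity to complex dynamics by establishing it for expanding Thurston maps, which include the Misiurewicz--Thurston rational maps. For later work on typical periodicity, see \cite{GG24,GSZ25,HHJL26,HKL26,HJXZ26}. These results perturb the potential in an infinite-dimensional space, and they say nothing about a given potential.

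The potential that matters most in complex dynamics is given in advance. It is the \emph{geometric potential} $-\log\|f'\|$, whose pressure function encodes the fractal geometry of $J$. Li and Zhang ask in \cite[Section~1.2]{LZ25} whether periodic optimization is typical for it among topological Collet--Eckmann maps. It can only be perturbed through finitely many parameters, and it is singular at the critical points. D.~Coronel and J.~Rivera-Letelier \cite{CRL17} showed that its equilibrium states can diverge at zero temperature for quadratic-like maps. We do not settle the question of periodicity. We decide instead, for every single rational map, whether the optimal measures can have positive entropy.

The closest earlier result is due to Rui~Gao and Weixiao~Shen \cite{GS22}. For a real-analytic expanding circle map, they proved that all maximizing measures of a real-analytic potential have zero entropy unless the potential is cohomologous to a constant. This applies to the geometric potential of a Blaschke product that expands the unit circle. A related theorem for $2\times2$ matrices is due to J.~Bochi and M.~Rams \cite{BR16}. Both settings are uniformly hyperbolic and have a one-dimensional order structure. A general Julia set has neither feature.

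\subsection{Main Results}
Write $\chi(\mu)\coloneqq\int\log\|f'\|\,\mathrm{d}\mu$ for the Lyapunov exponent and $h_\mu$ for the entropy. Let $\ci$ and $\cs$ be the infimum and the supremum of $\chi$ on $\M$.

\begin{theorem}[{\bf Rigidity of Lyapunov-optimizing measures}]\label{t_main}
Let $f$ be a rational map of degree at least $2$. Then the following statements hold:
\begin{enumerate}
\item[(i)] There exists $\mu\in\M$ with $h_\mu>0$ and $\chi(\mu)=\ci$ if and only if $f$ is exceptional.
\item[(ii)] There exists $\mu\in\M$ with $h_\mu>0$ and $\chi(\mu)=\cs$ if and only if $f$ is conjugate to a power map.
\end{enumerate}
\end{theorem}

When $J$ contains a critical point, $\chi$ need not be lower semicontinuous, and a limit of almost minimizing measures need not be minimizing. So the next theorem is not a formal consequence of the first. Denote the geometric pressure by $P(t)\coloneqq\sup\{h_\mu-t\chi(\mu):\mu\in\M\}$.

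\begin{theorem}[{\bf Vanishing of the residual entropy}]\label{t_residual}
Let $f$ be a rational map of degree at least $2$ that is not exceptional. If $\mu_n\in\M$ and $\chi(\mu_n)$ tends to $\ci$ or to $\cs$, then $h_{\mu_n}\to0$. Consequently,
\begin{equation}\label{e_asymptotes}
\lim_{t\to+\infty}\bigl(P(t)+t\ci\bigr)=0=\lim_{t\to-\infty}\bigl(P(t)+t\cs\bigr).
\end{equation}
\end{theorem}

In particular, the entropy of geometric equilibrium states tends to zero with the temperature, whether or not these states converge. For exceptional maps the first limit in \eqref{e_asymptotes} equals $\log d$. Thus it takes only two values on the space of rational maps of degree $d$.

Let $\mathcal{L}(\alpha)$ be the set of $x\in J$ with $\frac1n\log\|(f^n)'(x)\|\to\alpha$. J.~Schmeling \cite{Sch99} showed that multifractal spectra vanish at their endpoints for typical H\"older potentials. For the Lyapunov spectrum of a rational map, no typicality is needed.

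\begin{cor}[{\bf Endpoints of the Lyapunov spectrum}]\label{c_spectrum}
If $f$ is not exceptional, then $\mathcal{L}(\cs)$ has Hausdorff dimension zero. So does $\mathcal{L}(\ci)$ if $\ci>0$.
\end{cor}

The condition $\ci>0$ is equivalent to the topological Collet--Eckmann condition \cite{PRS03}.

Our last theorem concerns all real-analytic potentials. By a \emph{real algebraic curve} we mean a set $C^{\R}\coloneqq\{z\in\hC:(z,\overline z)\in C\}$, where $C\subseteq\hC\times\hC$ is a complex algebraic curve.

\begin{theorem}[{\bf Rigidity for real-analytic potentials}]\label{t_analytic}
Let $f$ be a rational map of degree at least $2$ that is not a Latt\`es map, and let $\phi\colon\hC\to\R$ be real-analytic. If $\mu\in\M$ is an ergodic $\phi$-maximizing measure with $h_\mu>0$, then one of the following statements holds:
\begin{enumerate}
\item[(i)] Every measure in $\M$ is $\phi$-maximizing.
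\item[(ii)] There exists a real algebraic curve $Z$ with $f(Z)\subseteq Z$ and $\mu(Z)=1$.
\end{enumerate}
\end{theorem}

For Misiurewicz--Thurston maps, (i) means that $\phi$ is cohomologous to a constant, by the Liv\v{s}ic theorem of \cite{LZ25}. Alternative~(ii) cannot be omitted. Indeed, $Z$ is the zero set of a nonpositive real-analytic function, and this function is maximized by every invariant measure on $Z\cap J$. Nor can zero entropy be replaced by periodicity in a statement about all real-analytic potentials, as the Sturmian maximizing measures of T.~Bousch \cite{Bou00} show.

\subsection{Strategy and plan of the paper}
Let $\mu$ be an ergodic maximizing measure of positive entropy. We induce on a small disc to obtain a stationary process of contracting inverse branches. For this system the usual construction of sub-actions (see \cite{Bou00,CLT01}) gives a Lipschitz function $u$. Almost every past $\omega$ determines a real-analytic function $U_\omega$, which agrees with $u$ at almost every point having this past.

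The main step shows that $U_\omega$ does not depend on the past of a given point, at least along the directions that $\mu$ occupies. Knowing the past changes the probability of the next $n$ symbols only by a factor $e^{o(n)}$. Hence two pasts share a set of $n$-step futures of probability $e^{-o(n)}$. On that set the difference of their two functions is exponentially small. However, a nonzero analytic function is exponentially small only on a set of exponentially small probability. The last estimate is a version, for conditional measures, of the quasi-decay property of T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski \cite{DFSU21}.

For the geometric potential, $U_\omega$ records the affine structure on a leaf of the natural extension in the sense of M.~Lyubich and Y.~Minsky \cite{LM97}. Independence of the past then yields infinitely many local symmetries, and Levin's theorem applies. For an analytic potential we show that the Riemann surface of the resulting germ has finitely many sheets. This is in the spirit of the work of A.~Eremenko and S.~van~Strien \cite{EvS11,Er12} on invariant curves through repelling fixed points.

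Sections~\ref{s_notation} and~\ref{s_prelim} fix notation and collect known results, and Section~\ref{s_assumptions} lists the standing hypotheses. The induced system is built in Section~\ref{s_mane}, and the main step is carried out in Section~\ref{s_past}. The three theorems are proved in Sections~\ref{s_main}, \ref{s_residual}, and~\ref{s_analytic}.

\section{Notation}\label{s_notation}

We write $\|g'\|$ for the norm of the derivative in the spherical metric, $B(x,r)$ for a spherical disc, and $D(z,r)$ for a Euclidean disc. If $B=D(z,r)$, then $cB\coloneqq D(z,cr)$. Birkhoff sums are denoted by $S_n\phi$.

The natural extension of $f|_J$ is the space of orbits $\hx=(x_n)_{n\in\Z}$ in $J$, with the shift $T$. The lift of $\mu\in\M$ is $\hmu$. The germ of $f^{-n}$ sending $x_0$ to $x_{-n}$, if it exists, is denoted by $g_{\hx,n}$. A holomorphic extension of this germ to a disc is automatically univalent.

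The measure of maximal entropy is $\mu_f$. It has support $J$ and continuous local potentials, and $f^*\mu_f=d\,\mu_f$. Here pullbacks by holomorphic or antiholomorphic maps are defined by pulling back local potentials.

All measures are completed, so that projections of Borel sets are measurable.

\section{Preliminaries}\label{s_prelim}

We recall the ergodic theory that we need, and then draw two consequences from Levin's theorem.

\subsection{Ergodic theory of rational maps}
For statement~(i) below see \cite{Pr93,Ly83,PU10}. For statements~(ii) and~(iii) see \cite[Chapter~11]{PU10}.

\begin{prop}\label{p_known}
Let $f$ be a rational map of degree $d\geq2$, and $\mu\in\M$.
\begin{enumerate}
\item[(i)] We have $\chi(\mu)\geq0$ and $h_\mu\leq\min\{2\chi(\mu),\log d\}$. The entropy is upper semicontinuous on $\M$.
\item[(ii)] If $\mu$ is ergodic and $\chi(\mu)>0$, then for $\hmu$-a.e.\ $\hx$ all germs $g_{\hx,n}$ extend to a common disc about $x_0$.
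\item[(iii)] Under the same hypotheses, $h_\mu=\int I\,\mathrm{d}\hmu$, where $e^{-I(\hx)}$ is the conditional probability of $x_{-1}$ given $x_0$.
\end{enumerate}
\end{prop}

We also use three classical facts. For each $\rho>0$ there is $l$ with $f^l(J\cap B(x,\rho))=J$ for all $x\in J$. The local degrees of the iterates of $f$ at points of $J$ are bounded. Koebe's distortion theorem holds in the spherical metric for inverse branches on small discs, since their images avoid one of two fixed periodic cycles.

\subsection{Local symmetries}
Let $D$ be a disc that meets $J$. We call a holomorphic map $\sigma\colon D\to\hC$ a \emph{symmetry} if $\sigma^*\mu_f=\mu_f$ on $D$. This holds whenever $f^n\circ\sigma=f^n$ for some $n$. The following is contained in \cite[Theorem~1]{Le90}; see also \cite{DFG23}.

\begin{theorem}[G.~Levin]\label{t_levin}
If $f$ is not exceptional, then every normal family of univalent symmetries on $D$ with no constant limit function is finite.
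\end{theorem}

\begin{lemma}\label{l_finite}
If $f$ is not exceptional, then every normal family of symmetries on $D$ is finite.
\end{lemma}

\begin{proof}
Otherwise some sequence of distinct symmetries converges. The limit is a symmetry, because the potentials of $\mu_f$ are continuous. So it is nonconstant, and it is univalent near some point of the perfect set $J$. On a small disc about this point, a tail of the sequence contradicts Theorem~\ref{t_levin}.
\end{proof}

The next lemma is used only for Theorem~\ref{t_analytic}.

\begin{lemma}\label{l_essential}
If $f$ is not exceptional, then there is a number $M$ with the following property. Let $g$ be meromorphic on a punctured disc about $0$, with an essential singularity at $0$. Suppose that for some $m,n\geq1$ we have $f^n(g(\zeta s))\equiv f^n(g(s))$ whenever $\zeta^m=1$. Then at most $M$ of the $m$ functions $s\mapsto g(\zeta s)$ are distinct.
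\end{lemma}

\begin{proof}
Put $g_j(w)\coloneqq g(e^{w+2\pi ij/m})$. Let $b(w)\coloneqq\max_jg_j^\#(w)$, where $\#$ denotes the norm of the derivative from the Euclidean to the spherical metric. Since the singularity is essential, $\limsup b(w)>0$ as $\operatorname{Re}w\to-\infty$ \cite{LV57}.

We apply the Brody--Zalcman rescaling. If this upper limit is finite, choose points $w_k$ realizing it. Otherwise choose $v_k$ with $\operatorname{Re}v_k\to-\infty$ and $b(v_k)\to\infty$, and let $w_k$ maximize $(1-|w-v_k|)b(w)$ on $D(v_k,1)$. In both cases, along a subsequence, $g_j(w_k+t/b(w_k))$ converges to a meromorphic function $\Pi_j(t)$ on $\C$ with $\Pi_j^\#\leq2$. After relabeling, $\Pi_0^\#(0)=1$. The function $f^n\circ\Pi_j$ does not depend on $j$, so no $\Pi_j$ is constant.

If $g_i\neq g_j$, then $(g_i,g_j)$ takes values in a component of the curve $\{f^n(z)=f^n(z')\}$ other than the diagonal. The same is then true of $(\Pi_i,\Pi_j)$. Such a component meets the diagonal in a finite set, so $\Pi_i\neq\Pi_j$.

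Suppose now that along some sequence of examples the number of distinct $\Pi_j$ tends to infinity. We may assume that the functions $\Pi_0$ converge. The limit is nonconstant, so by Picard's theorem it maps some noncritical point into $J$. Hence the functions $\Pi_0$ eventually have convergent inverse branches on a fixed disc meeting $J$. The maps $\Pi_j\circ\Pi_0^{-1}$ form an infinite equicontinuous family of symmetries, contrary to Lemma~\ref{l_finite}.
\end{proof}

\section{The Assumptions}\label{s_assumptions}

The following hypotheses are in force in Sections~\ref{s_mane} and~\ref{s_past}, in Proposition~\ref{p_affine}, and in Section~\ref{s_analytic}.

\begin{assumptions}\quad
\begin{enumerate}
\item $f$ is a rational map of degree $d\geq2$.
\item Either $\phi=\pm\log\|f'\|$, or $\phi\colon\hC\to\R$ is real-analytic.
\item $\mu\in\M$ is ergodic and $\phi$-maximizing, and $h_\mu>0$.
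\end{enumerate}
\end{assumptions}

We write $\ophi\coloneqq\phi-Q(f,\phi)$. By Proposition~\ref{p_known}~(i), $\phi$ is integrable and $\chi(\mu)>0$.

\section{The Ma\~n\'e lemma for an induced system}\label{s_mane}

In this section we code $\mu$ by a stationary sequence of conformal contractions of one disc. We then construct the sub-action $u$ and the functions $U_\omega$.

\subsection{The induced process}
Put $\theta\coloneqq e^{-\chi(\mu)/4}$, and let $B=D(p,r)\subseteq\C$. We call $n\geq1$ a \emph{good time} for $x\in J$ if $f^n(x)\in B$ and, for each $1\leq j\leq n$, there is a branch of $f^{-j}$ on $4B$ that sends $f^n(x)$ to $f^{n-j}(x)$ and has spherical derivative at most $\theta^j$. Let
\begin{equation*}
\Lambda\coloneqq\{\hx: n\text{ is a good time for }x_{-n}\text{ for every }n\geq1\}.
\end{equation*}

\begin{lemma}\label{l_induce}
The disc $B$ can be chosen so that $\hmu(\Lambda)>0$ and the following statements hold:
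\begin{enumerate}
\item[(i)] If $n$ is a good time for $x\in B$, then the corresponding branch $w$ of $f^{-n}$ satisfies $w(4B)\subseteq2B$ and $|w'|\leq1/10$.
\item[(ii)] For $\hx\in\Lambda$ and $n\geq1$, we have $T^n\hx\in\Lambda$ if and only if $n$ is a good time for $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a.e.\ $\hx$, the sequence $\theta^{-2n}\|g_{\hx,n}'(x_0)\|$ tends to zero, so it attains its maximum at some $n_0\geq0$. The orbit $\widehat y=T^{-n_0}\hx$ satisfies $\|g_{\widehat y,n}'(y_0)\|\leq\theta^{2n}$ for all $n$. Such orbits therefore have positive measure. By Proposition~\ref{p_known}~(ii) and Koebe's theorem, almost every one of them lies in $\Lambda$ for all sufficiently small discs $B\ni y_0$.

Fix $N$ with $\theta^N\leq1/100$. Since $\mu$ has no atoms, we may assume that $y_0$ is finite and not periodic. For small $B$, we then have $f^j(B)\cap B=\emptyset$ for $0<j<N$, and the spherical density varies on $4B$ by a factor less than $2$. These two conditions imply (i). One of the countably many discs with rational data satisfies them and has $\hmu(\Lambda)>0$. Statement~(ii) follows by composing branches, using (i).
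\end{proof}

Let $\PP$ be the normalized restriction of $\hmu$ to $\Lambda$. It is ergodic for the first return map. For $n\in\Z$, let $\xi_n\in B$ be the position at the $n$-th return, so that $\xi_0=x_0$. Write $\xi_{n+1}=f^{\tau_n}(\xi_n)$, where $\tau_n$ is the return time. Let $w_n\colon4B\to2B$ be the branch of $f^{-\tau_n}$ with $w_n(\xi_{n+1})=\xi_n$.

We regard these branches as \emph{letters} of a countable alphabet. A finite word $W=w_0\cdots w_{n-1}$ is identified with the map $w_0\circ\dots\circ w_{n-1}$, and its cylinder is $[W]$. The \emph{past} is $\omega=(\dots,w_{-2},w_{-1})$, and $\omega W$ is the past obtained by appending $W$. The \emph{future} $(w_n)_{n\geq0}$ and the point $\xi_0$ determine each other, by the two parts of Lemma~\ref{l_induce}. We denote by $\PP_\omega$ the conditional law given the past, and by $\PP^\xi$ the conditional law given $\xi_0=\xi$.

The process $(w_n)_{n\in\Z}$ determines $\hx$. The letter $w_0$ has finite Shannon entropy, since $\tau_0$ is integrable and at most $d^\tau$ letters have return time $\tau$. By Abramov's formula, the process has entropy $h\coloneqq h_\mu/\hmu(\Lambda)>0$. The theorems of Shannon--McMillan--Breiman and Birkhoff give, almost surely,
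\begin{gather}
-\tfrac1n\log\PP[w_0\cdots w_{n-1}]\to h,\qquad
-\tfrac1n\log\PP_\omega[w_0\cdots w_{n-1}]\to h,\label{e_smb}\\
-\tfrac1n\log\PP^{\xi_0}[w_{-n}\cdots w_{-1}]\to h,\label{e_smb_back}\\
-\tfrac1n\log|(w_0\cdots w_{n-1})'(\xi_n)|\to\lambda\coloneqq\chi(\mu)/\hmu(\Lambda).\label{e_lyap}
\end{gather}

For a past $\omega$, write $G_n\coloneqq w_{-n}\circ\dots\circ w_{-1}$ and define the \emph{affine chart}
\begin{equation*}
\psi_\omega\coloneqq\lim_{n\to\infty}\frac{G_n-G_n(p)}{G_n'(p)} .
\end{equation*}
The limit exists because the letters contract uniformly and $w''/w'$ is uniformly bounded on $3B$. The maps $\psi_\omega$ are univalent on $4B$ and normalized at $p$, so they satisfy uniform Koebe bounds. For every word $W$ there are $a,b\in\C$ with
\begin{equation}\label{e_chart}
\psi_\omega\circ W=a\,\psi_{\omega W}+b,
\end{equation}
and $|a|$ is uniformly comparable to $|W'|$ on $B$.

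\subsection{The sub-action}

\begin{prop}\label{p_mane}
There exist a Lipschitz function $u$ on $3B$ and a measurable family of real-analytic functions $U_\omega$ on $3B$, with uniformly bounded Lipschitz norms, such that almost surely:
\begin{enumerate}
\item[(i)] $U_\omega(\xi_0)=u(\xi_0)$.
\item[(ii)] $U_{\omega w_0}\circ f^{\tau_0}=U_\omega+S_{\tau_0}\ophi$ near $\xi_0$.
\end{enumerate}
If $\phi=\pm\log\|f'\|$, then $U_\omega-U_{\tom}\pm\log|\psi_\omega'/\psi_{\tom}'|$ is constant for any two pasts $\omega$ and $\tom$ in the family.
\end{prop}

\begin{proof}
If a word $W$ is a branch of $f^{-N}$, put $A_W\coloneqq(S_N\ophi)\circ W$. Then $A_{WV}=A_W\circ V+A_V$. The functions $A_W$ are uniformly Lipschitz on $3B$. For $\phi=\pm\log\|f'\|$ this is Koebe's theorem, since $A_W\pm\log\|W'\|$ is constant. For real-analytic $\phi$ it follows from the bounds $\theta^j$ on the intermediate branches.

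A nonempty word $W$ has a fixed point in $2B$, which is a repelling periodic point of $f$. At this point $A_W\leq0$, by the definition of $Q(f,\phi)$. Hence $u\coloneqq\sup_WA_W$ is finite and Lipschitz on $3B$. For every letter $w$ we have $u\geq u\circ w+A_w$. In particular,
\begin{equation*}
u(\xi_1)-u(\xi_0)-S_{\tau_0}\ophi(\xi_0)\geq0 .
\end{equation*}
The left-hand side has mean zero, by stationarity, Kac's formula, and $\int\ophi\,\mathrm{d}\mu=0$. So equality holds almost surely.

The sequence $A_{G_n}+u\circ G_n$ is nonincreasing, is uniformly Lipschitz, and almost surely equals $u(\xi_0)$ at $\xi_0$. Let $U_\omega$ be its limit. Then (i) and (ii) hold, and
\begin{equation*}
U_\omega(z)-U_\omega(z_0)=\lim_{n\to\infty}\bigl(A_{G_n}(z)-A_{G_n}(z_0)\bigr).
\end{equation*}
For $\phi=\pm\log\|f'\|$, this says that $U_\omega(z)\pm\log\bigl((1+|z|^2)|\psi_\omega'(z)|\bigr)$ is constant. For real-analytic $\phi$, the limit is $\sum_{j\geq1}\bigl(\phi(g_j(z))-\phi(g_j(z_0))\bigr)$, where $g_j$ is the branch of $f^{-j}$ along $\omega$. Since $\|g_j'\|\leq\theta^j$, the complexified series converges uniformly in a complex neighborhood of $z_0\in\R^2$. So $U_\omega$ is real-analytic in both cases.
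\end{proof}

\section{Independence of the past}\label{s_past}

This section contains the main step of the paper, Proposition~\ref{p_past}. We first identify the directions that $\mu$ occupies, and then estimate the probability of sublevel sets.

\subsection{Affine hulls}
Let $L_\omega$ be the smallest real affine subspace of $\C$ that contains $\psi_\omega(\xi_0)$ with $\PP_\omega$-probability one.

\begin{lemma}\label{l_hull}
The dimension of $L_\omega$ is almost surely a constant $q\in\{1,2\}$. For a.e.\ $\omega$ and every word $W$ with $\PP_\omega[W]>0$, we have $L_\omega=aL_{\omega W}+b$, with $a$ and $b$ as in \eqref{e_chart}.
\end{lemma}

\begin{proof}
Conditioning $\PP_\omega$ on $[W]$ and shifting gives $\PP_{\omega W}$. So \eqref{e_chart} yields $aL_{\omega W}+b\subseteq L_\omega$. Thus the dimension does not increase along orbits. It is constant by ergodicity, and the inclusion is an equality. If the dimension were zero, the past would determine the future, contrary to $h>0$.
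\end{proof}

A \emph{hyperplane} of $L_\omega$ is a line if $q=2$ and a point if $q=1$.

\subsection{Sublevel sets}

\begin{lemma}\label{l_sublevel}
For each integer $k\geq0$ there exist $\gamma>0$ and sets $\Omega\subseteq\Lambda$ of probability arbitrarily close to $1$ with the following property. Let $C\geq1$, and let $\delta>0$ be sufficiently small in terms of $k$, $\Omega$, and $C$. Then for a.e.\ $\omega$, every unit vector $e$ parallel to $L_\omega$, and every $H\colon\psi_\omega(2B)\to\R$ of $C^{k+1}$ norm at most $C$,
\begin{equation*}
\PP_\omega\Bigl(\Omega\cap\bigl\{|H(\psi_\omega(\xi_0))|\leq\delta,\ |\partial_e^kH(\psi_\omega(\xi_0))|\geq1/C\bigr\}\Bigr)\leq\delta^\gamma .
\end{equation*}
\end{lemma}

\begin{proof}
Call $\omega$ \emph{$\eta$-diffuse} if
\begin{equation*}
\PP_\omega\bigl(\dist(\psi_\omega(\xi_0),Y)\leq2\eta\bigr)\leq1-\eta\qquad\text{for every hyperplane $Y$ of }L_\omega .
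\end{equation*}
The support of the conditional law of $\psi_\omega(\xi_0)$ contains $q+1$ affinely independent points. So a.e.\ $\omega$ is $\eta$-diffuse for all small $\eta$. Fix $\eta\in(0,1)$ for which the diffuse pasts have probability $\kappa>0$. Fix $m$ such that $\diam\psi_\omega(V(B))\leq\eta$ for all $\omega$ and all words $V$ of length $m$. By Egorov's theorem, choose $\Omega$ on which two limits are uniform: the limit \eqref{e_lyap}, and the convergence to $\kappa$ of the frequency of those $n$ for which $\omega w_0\cdots w_{n-1}$ is diffuse.

Put $H_j\coloneqq\partial_e^jH$ and $\delta_j\coloneqq\delta^{5^{-j}}$. For small $\delta$ we have $\delta_k<1/C$. So the event in braces is contained in the union, over $0\leq j<k$, of the events
\begin{equation*}
E_j\coloneqq\bigl\{|H_j(\psi_\omega(\xi_0))|\leq\delta_j,\ |H_{j+1}(\psi_\omega(\xi_0))|>\delta_{j+1}\bigr\}.
\end{equation*}
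We discard from $E_j$ the null set where $\psi_\omega(\xi_0)\notin L_\omega$. Fix $j$, and write $\epsilon\coloneqq\delta_{j+1}$, so that $\delta_j=\epsilon^5$. Call a word $W$ with $\PP_\omega[W]>0$ \emph{thin} if the cylinders $[WV]$ that meet $E_j$, with $V$ of length $m$, have total $\PP_\omega$-probability at most $(1-\eta)\PP_\omega[W]$.

\smallskip
\emph{Claim.} Suppose that $\omega W$ is diffuse and that $\epsilon^3\leq|a|\leq\epsilon^2$ in \eqref{e_chart}. Then $W$ is thin.
\smallskip

Let $t,t'\in L_\omega$ be values of $\psi_\omega(\xi_0)$ on $E_j\cap[W]$. Then $|t'-t|=O(|a|)$. Taylor's formula gives $|\mathrm{d}H_j(t)(t'-t)|=O(\epsilon^5+|a|^2)$, whereas $|\mathrm{d}H_j(t)e|>\epsilon$. So $t'$ lies within
\begin{equation*}
O\bigl(\epsilon^4+|a|^2/\epsilon\bigr)=O(\epsilon|a|)
\end{equation*}
of a hyperplane of $L_\omega$ that depends only on $t$. For small $\delta$ this distance is at most $\eta|a|$. Let $n$ be the length of $W$. By \eqref{e_chart} and Lemma~\ref{l_hull}, on $E_j\cap[W]$ the point $\psi_{\omega W}(\xi_n)$ lies within $\eta$ of a fixed hyperplane of $L_{\omega W}$. On each cylinder $[WV]$ meeting $E_j$, it therefore lies within $2\eta$ of this hyperplane. Since $\omega W$ is diffuse, the claim follows.

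\smallskip
Put $s\coloneqq\lambda^{-1}\log(1/\epsilon)$. Uniformly on $\Omega$, the condition on $|a|$ holds for all prefixes of the future with length between $(2+o(1))s$ and $(3-o(1))s$. So every future arising in $\Omega$ has at least $\kappa s/2$ thin prefixes. At least $\kappa s/(2m)$ of them have lengths in a single residue class $i$ modulo $m$.

For fixed $i$, let $N_l$ count the thin prefixes among those of lengths $i,i+m,\dots,i+(l-1)m$. Define $M_l\coloneqq(1-\eta)^{-N_l}$ if the cylinder of the prefix of length $i+lm$ meets $E_j$, and $M_l\coloneqq0$ otherwise. By the definition of thinness, $(M_l)$ is a nonnegative $\PP_\omega$-supermartingale with $M_0\leq1$. Summing over $i$, we obtain
\begin{equation*}
\PP_\omega(\Omega\cap E_j)\leq m(1-\eta)^{\kappa s/(2m)} .
\end{equation*}
Since $s\geq5^{-k}\lambda^{-1}\log(1/\delta)$, summing over $j$ proves the lemma.
\end{proof}

\subsection{Two pasts of the same point}
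By a \emph{typical triple} $(\xi,\omega,\tom)$ we mean almost every outcome of the following experiment. The point $\xi$ has the law of $\xi_0$, and the pasts $\omega$ and $\tom$ are drawn independently from $\PP^\xi$.

\begin{prop}\label{p_past}
Let $v$ be a Lipschitz function on $3B$. Let $V_\omega$ be a measurable family of real-analytic functions on $3B$ with $V_\omega(\xi_0)=v(\xi_0)$ almost surely. Then for a typical triple, $V_\omega-V_{\tom}$ vanishes on $\psi_\omega^{-1}(L_\omega)$ near $\xi$.
\end{prop}

\begin{proof}
Put $H_{\omega,\tom}\coloneqq(V_\omega-V_{\tom})\circ\psi_\omega^{-1}$, and suppose that the conclusion fails. By analyticity, there are $k\geq0$ and a measurable choice of unit vectors $e_\omega$ parallel to $L_\omega$ such that $\partial_{e_\omega}^kH_{\omega,\tom}(\psi_\omega(\xi))\neq0$ with positive probability.

This derivative depends continuously on $\xi$, on $(\psi_\omega,V_\omega,e_\omega)$, and on $V_{\tom}$, where the functions are taken in the separable space $C^{k+1}(\overline{2B})$. Covering by countably many product neighborhoods, we find a disc $D\subseteq B$, sets of pasts $A$ and $\widetilde A$, and $C\geq1$ such that:
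\begin{itemize}
\item[(a)] The triple lies in $D\times A\times\widetilde A$ with positive probability.
\item[(b)] For \emph{all} $\omega\in A$ and $\tom\in\widetilde A$, we have $|\partial_{e_\omega}^kH_{\omega,\tom}|\geq1/C$ on $\psi_\omega(D)$. Moreover, $H_{\omega,\tom}$ on $\psi_\omega(2B)$ and $V_{\tom}$ on $2B$ have $C^{k+1}$ norms at most $C$.
\end{itemize}

Take $\gamma$ and $\Omega$ from Lemma~\ref{l_sublevel}. Shrink $\Omega$ slightly, so that on $\Omega$ the identity $V_\omega(\xi_0)=v(\xi_0)$ holds and the limits \eqref{e_smb} are uniform. Define
\begin{equation*}
S\coloneqq\Omega\cap\{\omega\in A,\ \xi_0\in D\},\qquad \widetilde S\coloneqq\Omega\cap\{\omega\in\widetilde A\}.
\end{equation*}
If $\PP(\Omega)$ is close enough to $1$, then $c\coloneqq\int\PP^{\xi_0}(S)\,\PP^{\xi_0}(\widetilde S)\,\mathrm{d}\PP$ is positive by (a). As the future and $\xi_0$ determine each other, the martingale convergence theorem gives
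\begin{equation*}
c_n\coloneqq\sum_{W}\frac{\PP(S\cap[W])\,\PP(\widetilde S\cap[W])}{\PP[W]}\longrightarrow c,
\end{equation*}
where $W$ runs over the words of length $n$ with $\PP[W]>0$.

Let $K_n(\tom)$ be the union of those cylinders $[W]$ of length $n$ for which $\PP_{\tom}(\widetilde S\cap[W])>0$. For each of them, \eqref{e_smb} gives $\PP_{\tom}[W]\leq e^{o(n)}\PP[W]$, uniformly. Disintegrating both factors in $c_n$ over the past, we get
\begin{equation}\label{e_overlap}
c_n\leq e^{o(n)}\int_{\widetilde A}\int_A\PP_\omega\bigl(S\cap K_n(\tom)\bigr)\,\mathrm{d}\PP(\omega)\,\mathrm{d}\PP(\tom).
\end{equation}

Consider an element of $S\cap K_n(\tom)$, with past $\omega$ and position $\xi$. The same cylinder contains an element of $\widetilde S$ with past $\tom$ and some position $\widetilde\xi$. Then $|\xi-\widetilde\xi|\leq10^{-n}\diam B$, and hence
\begin{equation*}
|H_{\omega,\tom}(\psi_\omega(\xi))|\leq|v(\xi)-v(\widetilde\xi)|+|V_{\tom}(\widetilde\xi)-V_{\tom}(\xi)|=O(10^{-n}).
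\end{equation*}
By (b) and Lemma~\ref{l_sublevel}, the integrand in \eqref{e_overlap} is $O(10^{-\gamma n})$. So $c_n\to0$, a contradiction.
\end{proof}

\begin{cor}\label{c_past}
For a typical triple, the sets $\psi_\omega^{-1}(L_\omega)$ and $\psi_{\tom}^{-1}(L_{\tom})$ coincide near $\xi$, and $U_\omega=U_{\tom}$ on them near $\xi$.
\end{cor}

\begin{proof}
The first assertion is trivial if $q=2$. If $q=1$, apply Proposition~\ref{p_past} with $v=0$ and with $V_\omega(z)$ equal to the signed distance from $\psi_\omega(z)$ to $L_\omega$. This gives one inclusion, and the other follows by symmetry. For the second assertion, apply the proposition to $u$ and $U_\omega$.
\end{proof}

\section{Proof of Theorem~\ref{t_main}}\label{s_main}

We first show that only exceptional maps carry an affine structure that is independent of the past.

\begin{prop}\label{p_affine}
Let $f$, $\phi$, $\mu$ satisfy the Assumptions. If $\psi_{\tom}\circ\psi_\omega^{-1}$ is affine for a typical triple, then $f$ is exceptional.
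\end{prop}

\begin{proof}
By hypothesis, the normalized chart $\psi^{\xi_0}\coloneqq(\psi_\omega-\psi_\omega(\xi_0))/\psi_\omega'(\xi_0)$ almost surely depends only on $\xi_0$. It is univalent on $4B$. By \eqref{e_chart}, almost surely,
\begin{equation}\label{e_linear}
\psi^{\xi_{-n}}\circ G_n=G_n'(\xi_0)\,\psi^{\xi_0}\qquad\text{for all }n\geq1 .
\end{equation}

Fix a typical $\xi$. By \eqref{e_smb_back} and Birkhoff's theorem, for large $n$ there are at least $e^{nh/2}$ words $G_n$ that have positive $\PP^\xi$-probability and total return time $O(n)$. So we can select such words $W_1,\dots,W_{k_n}$, with $k_n\to\infty$, that are branches of one and the same $f^{-N}$. The points $y_i\coloneqq W_i(\xi)\in B\cap J$ are distinct, since a point determines its future. Label the words so that $c_i\coloneqq W_i'(\xi)/W_1'(\xi)$ satisfies $|c_i|\leq1$. By Koebe's theorem, there is $r_*>0$, independent of $n$, such that
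\begin{equation*}
\sigma_i\coloneqq(\psi^{y_i})^{-1}\circ(c_i\,\psi^{y_1})
\end{equation*}
is defined on $D(y_1,r_*)$ and takes values in $2B$. These maps are distinct, as $\sigma_i(y_1)=y_i$. By \eqref{e_linear}, we have $\sigma_i\circ W_1=W_i$ near $\xi$. So $f^N\circ\sigma_i=f^N$ near $y_1$, and hence on all of $D(y_1,r_*)$.

Along a subsequence of $n$, the points $y_1$ converge to some $y\in J$. We obtain an infinite bounded family of symmetries on $D(y,r_*/2)$. By Lemma~\ref{l_finite}, $f$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Suppose that $h_\mu>0$ and $\chi(\mu)\in\{\ci,\cs\}$. After we pass to an ergodic component, the Assumptions hold with $\phi=\pm\log\|f'\|$. For a typical triple, put $\Theta\coloneqq\psi_{\tom}\circ\psi_\omega^{-1}$. By Corollary~\ref{c_past} and Proposition~\ref{p_mane}, $|\Theta'|$ is constant on $L_\omega$ near $\psi_\omega(\xi)$.

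If $q=2$, then $\Theta'$ is constant by the open mapping theorem. If $q=1$, then $\Theta$ maps a segment of $L_\omega$ into the line $L_{\tom}$. So the argument of $\Theta'$ is also constant on this segment, and $\Theta'$ is constant by the identity theorem. In both cases, Proposition~\ref{p_affine} shows that $f$ is exceptional.

Conversely, let $f$ be exceptional. In the flat orbifold metric, the derivative of $f$ has a constant norm $\varkappa>1$ (see \cite{Mil06}). On $J$, this metric is singular only at the finitely many postcritical points. So every ergodic measure on $J$ has exponent $\log\varkappa$, unless it is carried by a postcritical cycle. Such a cycle, of orbifold weight $\nu\geq2$, has exponent $\nu\log\varkappa$. Thus $\mu_f$ is always minimizing. Power maps have no postcritical cycle in $J$, so for them $\mu_f$ is also maximizing. Chebyshev and Latt\`es maps do have one, so for them every maximizing measure is atomic.
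\end{proof}

\section{Proofs of Theorem~\ref{t_residual} and Corollary~\ref{c_spectrum}}\label{s_residual}

To deal with the discontinuity of $\chi$, we separate the orbits that admit univalent pullbacks of definite size from the others. Only the former can carry entropy. This principle is familiar from the lifting of measures to Markov extensions (see \cite{BT07}).

Put $\Phi\coloneqq\log\|f'\|-\ci$. For small $\rho>0$, let $\mathcal{U}_\rho$ be the set of $\hx$ for which all germs $g_{\hx,n}$ exist and extend to $B(x_0,\rho)$.

\begin{lemma}\label{l_excess}
There is a constant $C_\rho$ such that for every ergodic $\mu\in\M$ and every $j\geq1$,
\begin{equation*}
\int_{\mathcal{U}_\rho}\bigl(S_j\Phi(x_0)-C_\rho\bigr)^+\,\mathrm{d}\hmu\leq j\,(\chi(\mu)-\ci).
\end{equation*}
\end{lemma}

\begin{proof}
Put $b(\hx)\coloneqq\inf_{n\geq0}S_n\Phi(x_{-n})\leq0$. We first show that $b$ is bounded below on $\mathcal{U}_\rho$. Let $\hx\in\mathcal{U}_\rho$ and $K_0\coloneqq J\cap\overline{B(x_0,\rho/2)}$. Take $l$, depending only on $\rho$, with $f^l(K_0)=J$. The compact set $K_1\coloneqq K_0\cap f^{-l}(g_{\hx,n}(K_0))$ satisfies $f^{l+n}(K_1)=K_0\supseteq K_1$. It therefore carries an $f^{l+n}$-invariant probability measure. By Koebe's theorem,
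\begin{equation*}
(l+n)\ci\leq\sup_{K_1}\log\|(f^{l+n})'\|\leq\log\|(f^n)'(x_{-n})\|+C_\rho
\end{equation*}
for some constant $C_\rho$. Since $\ci\geq0$, we get $b\geq-C_\rho$ on $\mathcal{U}_\rho$.

We may assume that $\hmu(\mathcal{U}_\rho)>0$. Regard $\Phi$ as a function of $\hx$ through $x_0$. Since $b\circ T=\min\{0,b+\Phi\}$, the function $b$ is finite a.e.\ by ergodicity, and $\Xi\coloneqq\Phi+b-b\circ T$ is nonnegative. As $(b-b\circ T^j)/j\to0$ in measure, Birkhoff's theorem gives $\int\Xi\,\mathrm{d}\hmu=\chi(\mu)-\ci$. On $\mathcal{U}_\rho$ we have $S_j\Phi\leq S_j\Xi+C_\rho$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_residual}]
Both $\chi$ and the entropy are upper semicontinuous. So the case of $\cs$ follows from Theorem~\ref{t_main} by passing to a limit measure.

Suppose that $\chi(\mu_n)\to\ci$ while $h_{\mu_n}$ stays bounded away from zero. Since entropies are at most $\log d$, the ergodic components of definite entropy have definite weight. So we may assume that each $\mu_n$ is ergodic. We may also assume that $\mu_n\to\mu$. Write $\mu=\mu^0+\mu^+$, collecting the ergodic components of zero and of positive entropy. The measure $\mu^+$ has no atoms. By Theorem~\ref{t_main}, $\mu^+$-a.e.\ point has exponent larger than $\ci$.

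Fix $\epsilon>0$, and choose $k$ with $2d\sum_{j\geq k}e^{-\epsilon j}<\epsilon$. As $\mu^0$ has zero entropy, $f^k$ is injective on a set of full $\mu^0$-measure. The critical points of $f^k$ in $J$ are not periodic, so they are $\mu$-null. A map that is injective on a compact set, and locally injective at each of its points, is injective on a neighborhood of it. Hence $f^k$ is injective on an open set $O$ with $\mu^0(J\setminus O)<\epsilon$. Next, choose $\rho$ so small that the closed $\rho$-neighborhood $N$ of the critical values of $f^k$ satisfies $\mu^+(N)<\epsilon$.

\smallskip
\emph{Claim.} Along a subsequence, the set of $\hx$ with $x_{-k}\notin O$ and with either $x_0\in N$ or $\hx\in\mathcal{U}_\rho$ has $\hmu_n$-measure less than $3\epsilon$.
\smallskip

The closed set $\{x_{-k}\notin O,\ x_0\in N\}$ has $\hmu$-measure less than $2\epsilon$. For the other part, pass to a subsequence along which $\hmu_n|_{\mathcal{U}_\rho}$ converges to a measure $\nu\leq\hmu$. The integrand in Lemma~\ref{l_excess} is continuous, even at critical points. So $\nu$-a.e.\ we have $S_j\Phi(x_0)\leq C_\rho$ for all $j$. Thus $\nu$ is singular to the lift of $\mu^+$, and it is bounded by the lift of $\mu^0$. The closed set $\{x_{-k}\notin O\}$ therefore has $\nu$-measure less than $\epsilon$. The claim follows.

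\smallskip
For $j\geq k$, let $Y_j(x)$ consist of the points $g(x)$, where $g$ is a branch of $f^{-j}$ on $B(x,\rho)$ whose image contains a critical value of $f$. To $Y_k(x)$ we add the point of $O\cap f^{-k}(x)$, if there is one. Distinct branches have disjoint images, so $Y_j(x)$ has at most $2d$ elements. If $x_0\notin N$ and $\hx\notin\mathcal{U}_\rho$, then there is a last $j\geq k$ for which $g_{\hx,j}$ extends to $B(x_0,\rho)$. For this $j$ we have $x_{-j}\in Y_j(x_0)$. So by the claim,
\begin{equation*}
\hmu_n\bigl(x_{-j}\in Y_j(x_0)\text{ for some }j\geq k\bigr)\geq1-3\epsilon .
\end{equation*}

Let $I$ be the function of Proposition~\ref{p_known}~(iii) for $\mu_n$, and put $I_j\coloneqq\sum_{i=0}^{j-1}I\circ T^{-i}$. Then $e^{-I_j}$ is the conditional probability of $x_{-j}$ given $x_0$. Hence the event $\{x_{-j}\in Y_j(x_0),\ I_j\geq\epsilon j\}$ has measure at most $2de^{-\epsilon j}$. It follows that
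\begin{equation*}
E\coloneqq\{I_j<\epsilon j\text{ for some }j\geq1\}
\end{equation*}
has measure at least $1-4\epsilon$. The maximal ergodic theorem gives $\int_EI\,\mathrm{d}\hmu_n\leq\epsilon$. Since $\hmu_n(I>s)\leq de^{-s}$, the $L^2$ norm of $I$ is at most a constant $C_d$. Therefore $h_{\mu_n}\leq\epsilon+C_d\sqrt{4\epsilon}$. For small $\epsilon$ this is a contradiction.

Finally, $P(t)+t\ci=\sup_\mu\bigl(h_\mu-t(\chi(\mu)-\ci)\bigr)$ is nonnegative for $t>0$. Only measures with $\chi(\mu)-\ci\leq(\log d)/t$ can contribute a positive value. This proves the first limit in \eqref{e_asymptotes}, and the second is obtained in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_spectrum}]
For every rational map and every positive $\alpha\in[\ci,\cs]$, the Hausdorff dimension of $\mathcal{L}(\alpha)$ is at most $\alpha^{-1}\inf_t(P(t)+t\alpha)$ \cite{GPR10,GPRR13}. Now apply \eqref{e_asymptotes}.
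\end{proof}

\section{Proof of Theorem~\ref{t_analytic}}\label{s_analytic}

For power maps and Chebyshev maps, $J$ lies in an invariant circle, so alternative~(ii) holds. We therefore assume in this section that $f$ is not exceptional, and that the Assumptions hold with $\phi$ real-analytic. We continue the germ given by Corollary~\ref{c_past} analytically and show that it has finitely many branches.

\subsection{The Riemann surface of the germ}
For a.e.\ orbit in $\Lambda$ we define objects with index $0$. The index $n$ will denote the same object at the $n$-th return. Let $\Psi_0$ be the inverse of $(\psi_\omega-\psi_\omega(\xi_0))/\psi_\omega'(\xi_0)$. It is defined on a disc $D(0,r_0)$ of fixed radius and takes values in $2B$ there.
\begin{itemize}
\item If $q=2$, put $Y\coloneqq\R$, $\widetilde f(z,y)\coloneqq(f(z),y+\ophi(z))$, and $\Gamma_0\coloneqq(\Psi_0,U_\omega\circ\Psi_0)$.
\item If $q=1$, put $Y\coloneqq\hC$, $\widetilde f(z,y)\coloneqq(f(z),f(y))$, and $\Gamma_0\coloneqq(\Psi_0,\Psi_0\circ\varrho)$. Here $\varrho$ is the reflection in the line through $0$ that corresponds to $L_\omega$.
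\end{itemize}
By \eqref{e_chart}, Proposition~\ref{p_mane}~(ii), and Lemma~\ref{l_hull},
\begin{equation}\label{e_leaf}
\Gamma_{n+1}(a_nt)=\widetilde f^{\tau_n}(\Gamma_n(t)),\qquad a_n\coloneqq(f^{\tau_n})'(\xi_n),\quad|a_n|\geq10 .
\end{equation}
Using these relations for $n<0$, we extend $\Gamma_0$ to a real-analytic map $\C\to\hC\times Y$. Its first coordinate $\Psi_0$ is meromorphic. It is transcendental, because it factors through arbitrarily high iterates of $f$.

Near $0$, the map $\Gamma_0$ parametrizes the graph of a germ $\gamma_0$ at $\xi_0$. This is the germ of $U_\omega$ if $q=2$, and the Schwarz reflection in the arc $\psi_\omega^{-1}(L_\omega)$ if $q=1$. By Corollary~\ref{c_past}, \emph{$\gamma_0$ almost surely depends only on $\xi_0$}.

The space of germs of real-analytic maps from $\hC$ to $Y$ is Hausdorff, by the identity theorem. Let $R_0$ be the component of $\gamma_0$. The projection $\pi\colon R_0\to\hC$ to the base point makes it a Riemann surface. As for algebraic functions, we add the branch points of finite order: whenever a component of the preimage of a punctured disc covers that disc finitely, we fill its puncture, if it is not already filled.

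Off the critical points of $\Psi_0$, the map $\Gamma_0$ defines germs. This gives a holomorphic map $\iota_0$ into $R_0$ with $\pi\circ\iota_0=\Psi_0$. A punctured neighborhood of a critical point covers a punctured disc finitely, so $\iota_0$ extends to $\C$. Hence $R_0$ is not hyperbolic. It is a torus, or a sphere with at most two punctures. Let $X_0$ be its compactification. Then $X_0\setminus\iota_0(\C)$ has at most two points, and none if $X_0$ is a torus. The pair $(X_0,\pi)$ depends only on $\xi_0$.

If $q=1$, evaluating a germ at its base point gives an antiholomorphic function $\pi'$. Since $\gamma_0$ is an involution, inversion of germs defines an anticonformal involution of $X_0$ that exchanges $\pi$ and $\pi'$.

Pushing graphs forward by $\widetilde f^{\tau_n}$ defines a holomorphic map to $R_{n+1}$, off a discrete subset of $R_n$. It is at most $d^{2\tau_n}$-to-one, so its singularities are removable. We obtain a holomorphic map $F_n\colon X_n\to X_{n+1}$ with
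\begin{equation}\label{e_F}
\pi\circ F_n=f^{\tau_n}\circ\pi,\qquad F_n(\iota_n(t))=\iota_{n+1}(a_nt).
\end{equation}
If $q=1$, then also $\pi'\circ F_n=f^{\tau_n}\circ\pi'$.

\begin{lemma}\label{l_algebraic}
Almost surely, $\pi$ extends continuously to $X_0$, and so does $\pi'$ if $q=1$.
\end{lemma}

\begin{proof}
The event $\{\deg F_0>1\}$ is measurable. Indeed, it says that there are two noncritical points of $f^{\tau_0}\circ\Psi_0$ at which $\Gamma_0$ defines different germs while $\widetilde f^{\tau_0}\circ\Gamma_0$ defines the same germ. So it is the projection of a Borel set.

\smallskip
\emph{Claim.} This event has positive probability.
\smallskip

Otherwise all $F_n$ are isomorphisms almost surely. Each $\iota_{-n}$ is injective on $D(0,r_0)$, so $\iota_0$ is injective on $\C$ by \eqref{e_F}. Thus $\iota_0$ is an isomorphism onto a sphere minus one point. As $\Psi_0$ is transcendental, this point is the unique essential singularity of $\pi$, and it depends only on $\xi_0$. Hence the maps $\iota_0$ belonging to two pasts of $\xi_0$ differ by an affine map of $\C$, and so do the maps $\Psi_0$. By Proposition~\ref{p_affine}, $f$ is exceptional. This contradiction proves the claim.

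\smallskip
By ergodicity, the degree $m$ of $F\coloneqq F_{n-1}\circ\dots\circ F_0$ almost surely tends to infinity with $n$. Let $E_n\subseteq X_n\setminus\iota_n(\C)$ be the set of points at which $\pi$, or $\pi'$ if $q=1$, has an essential singularity. By \eqref{e_F}, we have $F_n^{-1}(E_{n+1})=E_n$.

Suppose that $E_0\neq\emptyset$. Then the cardinality of $E_n$ is nonincreasing and equals $1$ or $2$. Starting at a later return, we may assume that it is constant. In suitable coordinates, $F$ is then a polynomial with $E_0=\{\infty\}$, or a monomial with $E_0=\{0,\infty\}$. So there is a coordinate $s$, centered at a point of $E_0$, such that $F(\zeta s)=F(s)$ whenever $\zeta^m=1$. In the monomial case this coordinate is global. With $N\coloneqq\tau_0+\dots+\tau_{n-1}$, the functions $f^N\circ\pi$ and (if $q=1$) $f^N\circ\pi'$ are invariant under these rotations.

If $q=2$, a germ is determined by its base point and its image under $F$. So the $m$ functions $\pi(\zeta s)$ are distinct, and Lemma~\ref{l_essential} gives $m\leq M$.

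If $q=1$, the $m$ pairs $(\pi(\zeta s),\pi'(\zeta s))$ are distinct, since equal pairs define the same germs. Because of the involution, each of $\pi$ and $\pi'$ has an essential singularity in $E_0$. Applying Lemma~\ref{l_essential} to $\pi(s)$ and to $\pi'(\overline s)$, with $1/s$ in place of $s$ if necessary, gives $m\leq M^2$.

Both bounds contradict $m\to\infty$.
\end{proof}

\subsection{The two alternatives}

\begin{proof}[Proof of Theorem~\ref{t_analytic}]
\emph{Case~1: $q=2$.} We prove (i). Fix a typical orbit. By Lemma~\ref{l_algebraic}, $\pi$ has a finite degree $k_n$ on $X_n$. Put $N\coloneqq\tau_{-n}+\dots+\tau_{-1}$ and $F\coloneqq F_{-1}\circ\dots\circ F_{-n}$. Then $\deg F=d^Nk_{-n}/k_0$.

Let $x\in X_0\setminus\iota_0(\C)$. By \eqref{e_F}, its preimages under $F$ are omitted by $\iota_{-n}$, so there are at most two of them. At one of them, $F$ has local degree at least $\frac12\deg F$. Since $\pi\circ F=f^N\circ\pi$, the map $f^N$ has local degree at least $d^N/(2k_0)$ at some preimage of $\pi(x)$. This holds for all $n$, so $\pi(x)\notin J$.

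Thus the open map $\iota_0$ covers the compact set $\pi^{-1}(J)$, and the image of some compact subset of $\C$ already covers it. The second coordinate of $\Gamma_0$ is continuous and factors through $\iota_0$. It is therefore bounded on $\Psi_0^{-1}(J)$. The functions $U_\omega$ are uniformly bounded, so \eqref{e_leaf} gives a constant $C$, independent of $n$, with
\begin{equation*}
|S_N\ophi|\leq C\qquad\text{on }J\cap\Psi_{-n}(D(0,r_0)).
\end{equation*}
The set $\Psi_{-n}(D(0,r_0))$ contains a disc of fixed radius about $\xi_{-n}\in J$. So a fixed iterate $f^l$ maps its intersection with $J$ onto $J$. Hence $S_{N-l}\ophi$ is bounded on $J$, uniformly as $N\to\infty$. It follows that $\int\ophi\,\mathrm{d}\nu=0$ for every $\nu\in\M$.

\smallskip
\emph{Case~2: $q=1$.} We prove (ii). The maps $\pi$ and $\pi'$ on $X_0$ have the same finite degree, because the involution exchanges them. So $\pi^*\mu_f-(\pi')^*\mu_f$ has total mass zero, and it is the Laplacian of a continuous function $v_0$ on $X_0$. By \eqref{e_F}, the function $v_1\circ F_0-d^{\tau_0}v_0$ is harmonic, hence constant. Thus $\osc v_1=d^{\tau_0}\osc v_0$.

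The finite number $\osc v_0$ depends measurably on the orbit. Indeed, up to an additive constant, $v_0\circ\iota_0$ is the only bounded continuous function on $\C$ with Laplacian $\Psi_0^*\mu_f-(\Psi_0\circ\varrho)^*\mu_f$. By Poincar\'e recurrence, $\osc v_0=0$ almost surely. This means that the reflection $\gamma_0=\Psi_0\circ\varrho\circ\Psi_0^{-1}$ of $\Psi_0(D(0,r_0))$ preserves $\mu_f$.

These reflections are uniformly Lipschitz on discs of a fixed radius about $\xi_0$. Choose a much smaller disc $D$ with $\PP(\xi_0\in D)>0$, and fix one reflection $\gamma_*$ arising from a point of $D$. For $\xi_0\in D$, the maps $\gamma_*\circ\gamma_0$ form a bounded family of symmetries on $D$. By Lemma~\ref{l_finite}, this family is finite. So a single reflection $\gamma$ occurs with positive probability, and its set of fixed points has positive $\mu$-measure.

The image of $X_0$ under $(\pi,\overline{\pi'})$ is an irreducible algebraic curve $C_0$, and $C_0^{\R}$ contains these fixed points. Let $C_n$ be the image of $C_0$ under $(f^n,\overline f{}^{\,n})$, where $\overline f(z)\coloneqq\overline{f(\overline z)}$. Then $f(C_n^{\R})\subseteq C_{n+1}^{\R}$, so $\mu(C_n^{\R})\geq\mu(C_0^{\R})>0$. Distinct irreducible curves meet in finite sets, and $\mu$ has no atoms. Hence only finitely many of the curves $C_n$ are distinct. The real algebraic curve $Z\coloneqq\bigcup_nC_n^{\R}$ satisfies $f(Z)\subseteq Z$, and $\mu(Z)=1$ by ergodicity.
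\end{proof}

\end{document}
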